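\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sd}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\osc}{osc}

\title{Superdiffusivity with a power-saving error\\ for a Brownian particle in the curl of the 2d GFF}
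\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a planar Brownian particle whose drift is the curl of a mollified Gaussian Free Field. Its mean square displacement is known to be asymptotic to a multiple of $t\sqrt{\log t}$, with a relative error that is a power of $1/\log t$. We determine it with a relative error that is a power of $1/t$. The answer is one universal function of $t/t_0$, expressed through the Laplace transform of an analytic function; the molecular diffusivity and the mollifier enter only through the time scale $t_0$. We also find the exact rate of this universality. If two models have the same $t_0$, their quenched laws at time $t$ are within $t^{-1/2+o(1)}$ in mean total variation, and the exponent $1/2$ cannot be improved for any two distinct models.
\end{abstract}

\section{Introduction}

The subject of this article is the large time behaviour of the planar diffusion
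\begin{equation}\label{eq:SDE}
\dd X(t)=\omega(X(t))\,\dd t+\sqrt{2\nu}\,\dd B(t),\qquad X(0)=0,
\end{equation}
where $\nu>0$, $B$ is a Brownian motion and $\omega$ is the curl of a mollified Gaussian Free Field (GFF). Every dyadic scale of the field enhances the diffusion coefficient
\[
D(t)=\frac{\mathbf E|X(t)|^2}{4t},
\]
which consequently diverges like $\sqrt{\log t}$. Our main theorem identifies $D(t)$ up to a negative power of $t$. There is a function $\Psi(y)=2y+b_0\log y+O(1/y)$, the same for all $\nu$ and all mollifiers, such that
\begin{equation}\label{eq:intro}
\Psi\big(D(t)^2\big)=\log(t/t_0)+O(t^{-\delta}).
\end{equation}
Here $t_0$ is a constant that depends on the model.

Logarithmic superdiffusion in two dimensions was predicted by Alder and Wainwright \cite{AW} and, by the renormalization group, by Forster, Nelson and Stephen \cite{FNS}. For \eqref{eq:SDE}, T\'oth and Valk\'o \cite{TV} conjectured $D(t)\approx\sqrt{\log t}$ and proved bounds of order $\log\log t$ and $\log t$ in the sense of Laplace transforms. In the same sense, Cannizzaro, Haunschmid-Sibitz and Toninelli \cite{CHT} obtained
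\[
(\log\log t)^{-1-\eps}\lesssim D(t)/\sqrt{\log t}\lesssim(\log\log t)^{1+\eps}.
\]
Chatzigeorgiou, Morfe, Otto and Wang \cite{CMOW} removed the double logarithms and worked in real time; see also \cite{MOW}. The sharpest result in the literature, as far as we know, is that of Armstrong, Bou-Rabee and Kuusi \cite{ABK}. They prove a quenched invariance principle for a wide class of critical drifts. For compactly supported nonnegative mollifiers, their Theorem A gives, in our normalization,
\begin{equation}\label{eq:ABK}
D(t)=\sqrt{\tfrac12\log t}+O\big((\log t)^{1/4+\eps}\big).
\end{equation}

All these works compare the generator with a deterministic operator. The disorder felt at time $t$ has strength $1/\sqrt{\log t}$, so such a comparison, even corrected to any finite order, leaves an error that is a power of $1/\log t$. We compare instead two \emph{random} generators, built from the same GFF with different $\nu$ and different mollifiers. Field theory suggests that they should agree up to power corrections once a single parameter is tuned (``dimensional transmutation''). We prove this with the optimal exponent. We then obtain \eqref{eq:intro} by taking as second model a weakly coupled one, whose perturbation series can be used up to an order proportional to $\log t$.

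The comparison treats separately the fluctuation and the mean of the difference $K$ of the two Green operators. The Malliavin derivative of $K$ is linear in $K$, up to an ultraviolet error, with a coefficient that is small \emph{because} the particle is superdiffusive. So the Gaussian Poincar\'e inequality makes $K$ almost deterministic. Locality and isotropy then leave only one degree of freedom in its mean.

The use of a spectral gap inequality, together with a condition on expectations, to construct and characterize renormalized objects comes from work on subcritical SPDEs \cite{LOTT,Te}. The test functions in Proposition \ref{p:mean} adapt the scale-by-scale expansion of \cite{CMOW}. Large-scale H\"older regularity for this model was first proved in \cite{ABK}; we need a version with all moments, uniformly in large $\nu$, and prove it differently. The bounds on the perturbation series rest on the Fock space estimates of \cite{CHT}. The earlier superdiffusivity theorems are not used.

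\subsection*{Organization of the article}
Section \ref{s:model} defines the model and states the results. Section \ref{s:prelim} introduces the Green operator and estimates its mean. Section \ref{s:gen} proves regularity estimates for the generator equation, and Section \ref{s:comp} compares two models. The main theorems are proved in Section \ref{s:proof}. Two technical lemmas are deferred to Appendix \ref{app}.

\section{The model and main results}\label{s:model}

\begin{assumption}\label{a:U}
The mollifier $U\colon\R^2\to\R$ is a radial Schwartz function with $\int U=1$.
\end{assumption}

A \emph{model} is a triple $\fm=(\nu,U,\ell)$ with $\nu,\ell>0$ and $U$ as above. Let $\xi$ be the whole-plane GFF, defined up to a constant, with covariance $-\log|x-y|$. Its law is $\PP$, with expectation $\E$. Set
\[
U_\ell=\ell^{-2}U(\cdot/\ell),\qquad\psi=U_\ell*\xi,\qquad\omega=\nabla^\perp\psi=(\partial_2\psi,-\partial_1\psi),
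\]
and let $X$ solve \eqref{eq:SDE}. The setting of \cite{CHT} is $\nu=1/2$, $\ell=1$. We write $p_t$ for the density of $X(t)$ given $\xi$, and $\mathbf P$, $\mathbf E$ for the joint law of $\xi$ and $B$. The environment seen from the particle, $\omega(X(t)+\cdot)$, is stationary in time \cite[Chapter 11]{KLO}.

When two models $\fm,\fm'$ are considered together they share the same $\xi$, and primes mark the objects attached to $\fm'$. By scale invariance of $\xi$, measuring lengths in units of $r$ and times in units of $r^2$ replaces $(\nu,U,\ell)$ by $(\nu,U,\ell/r)$.

\subsection{Main results}

\begin{thm}\label{th:main}
There are constants $\delta,c>0$, $b_0\in\R$ and a function $b$, analytic on $\{|u|<2c\}$ and real on the real axis, with the following property. Let
\begin{equation}\label{eq:Psi}
\Psi(y)=2y+b_0\log y+\int_0^ce^{-uy}\,b(u)\,\dd u,
\end{equation}
which is increasing for large $y$. For every model $\fm$ there is $t_0=t_0(\fm)>0$ such that, as $t\to\infty$,
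\begin{equation}\label{eq:main}
\mathbf E|X(t)|^2=4t\sqrt{\Psi^{-1}\big(\log(t/t_0)\big)}+O(t^{1-\delta}).
\end{equation}
\end{thm}

By scaling, $t_0(\nu,U,\ell)=\ell^2t_0(\nu,U,1)$. Hence any two models can be given the same $t_0$ by dilating one of the mollifiers. The second theorem says how close they then are.

\begin{thm}\label{th:univ}
If $t_0(\fm)=t_0(\fm')$, then for every $\eps>0$, as $t\to\infty$,
\begin{equation}\label{eq:univ}
\E\|p_t-p'_t\|_{L^1(\R^2)}=O(t^{-1/2+\eps}),\qquad \mathbf E|X(t)|^2=\mathbf E|X'(t)|^2+O(t^{1/2+\eps}).
\end{equation}
The first exponent is optimal: if $\E\|p_t-p_t'\|_{L^1(\R^2)}=O(t^{-1/2-\eps})$ for some $\eps>0$, then $\nu=\nu'$ and $U_\ell=U'_{\ell'}$.
\end{thm}

\begin{remark}
Theorem \ref{th:main} gives $D(t)^2=\frac12\log t-\frac{b_0}2\log\log t+O(1)$. This contains \eqref{eq:ABK}, and shows that the Laplace transform of $\mathbf E|X(t)|^2$ studied in \cite{CHT} is asymptotic to $\lambda^{-2}\sqrt{8|\log\lambda|}$. The integral in \eqref{eq:Psi} has the asymptotic series $\sum_nb^{(n)}(0)y^{-n-1}$. The point of the theorem lies beyond every fixed order of this series: its coefficients are bounded by $C^{n+1}n!$, and its truncated Borel sum describes the diffusion with a polynomially small error.
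\end{remark}

\begin{remark}
By Theorem \ref{th:univ} there is a single function $F$ such that $D(t)=F(t/t_0)+O(t^{-1/2+\eps})$ for all models. The representation \eqref{eq:Psi} of $F$ is only proved with a small exponent $\delta$. The number $b_0$ and the Taylor coefficients of $b$ are obtained as limits of explicit perturbative quantities, which we do not evaluate. We expect that averaging over $\xi$ reduces the second error in \eqref{eq:univ} to $O(t^\eps)$, but we do not prove this.
\end{remark}

\section{Preliminaries}\label{s:prelim}

Until the end of Section \ref{s:comp}, constants may depend on the mollifiers, on a positive lower bound for the molecular diffusivities, and on the auxiliary parameters of the statement at hand. \emph{They are otherwise uniform in $\nu$ and $\ell$.} We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$ and $\|\cdot\|=\|\cdot\|_2$. We set $\osc_Eu=\sup_Eu-\inf_Eu$, with $E=\R^2$ if it is omitted. For a disc $B$, the space $L^p_0(B)$ consists of the $L^p$ functions supported in $B$ with integral zero; it embeds in $\dot H^{-1}$ if $p>1$. Finally, $\varrho$ is a fixed smooth radial probability density supported in $B_1$, and $\varrho_a=a^{-2}\varrho(\cdot/a)$.

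\subsection{The Green operator}

For now let $\psi$ be any smooth function, $\omega=\nabla^\perp\psi$, and $\cL=-\nu\Delta-\omega\cdot\nabla$. We use three classical facts. First, the Jacobian $\{u,v\}=\partial_1u\,\partial_2v-\partial_2u\,\partial_1v$ satisfies
\begin{equation}\label{eq:wente}
\|\{u,v\}\|_{\dot H^{-1}}\le C\|\nabla u\|\,\|\nabla v\|,\qquad\|\{u,v\}\|_{\dot H^{-1}}\le\|(u-c)\nabla v\|\quad(c\in\R).
\end{equation}
The former is Wente's inequality (see \cite{CLMS}) and the latter is an integration by parts. Second, let $v\in H^1_{\rm loc}$, $x\in\R^2$ and $\rho>0$. Averaging the one-dimensional Sobolev inequalities over the radius, we find a circle $\Gamma$ centred at $x$, with radius in $(\rho,2\rho)$, such that
\begin{equation}\label{eq:circle}
\osc_\Gamma v\le C\|\nabla v\|,\qquad\max_\Gamma|v|^2\le C\rho^{-1}\|v\|\|\nabla v\|+C\rho^{-2}\|v\|^2,
\end{equation}
with norms taken over $B_{2\rho}(x)\setminus B_\rho(x)$. Third, if $\cL u=f$ in a disc of radius $\rho$ and $u=0$ on its boundary, then for $1<p\le\infty$
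\begin{equation}\label{eq:stamp}
\sup|u|\le C\rho^{2-2/p}\|f\|_p .
\end{equation}
This is Stampacchia's estimate. Its constant does not depend on $\omega$, since the drift term vanishes when the equation is tested with $(u-c)_+$.

\begin{lem}\label{l:green}
\begin{enumerate}
\item[(i)] For $f\in\dot H^{-1}$ there is a unique $u=Gf\in\dot H^1$, up to constants, with $\cL u=f$. It satisfies $\nu\|\nabla u\|^2\le\langle f,u\rangle$, so $\|G\|_{\dot H^{-1}\to\dot H^1}\le1/\nu$. The adjoint $G^*$ corresponds to the drift $-\omega$. The number $\langle g,Gf\rangle$ is continuous in $\nu$ and under locally uniform convergence of $\omega$.
\item[(ii)] Let $f\in L_0^p(B_r)$, $p>1$ and $\rho\ge r$. The supremum and infimum of $u=Gf$ over $\{|x|\ge\rho\}$ are attained on $\partial B_\rho$. Moreover, with $\Theta(\rho)=\rho^{-1}\inf_c\|\psi-c\|_{L^2(B_\rho)}$,
\begin{equation}\label{eq:crude}
\osc u\le Cr^{2-2/p}\|f\|_p,\qquad\|\nabla u\|_{L^2(|x|>2\rho)}\le C(1+\Theta(2\rho))\osc_{|x|\ge\rho}u .
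\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
If $\cL u=0$ and $u\in\dot H^1$, then by \eqref{eq:circle} the oscillation of $u$ tends to zero along a sequence of large circles. By the maximum principle $u$ is constant. If $\psi$ has compact support, existence, the energy bound and the adjoint relation follow from Lax--Milgram. The general case, and continuity, follow by weak compactness and uniqueness.

By local regularity it also suffices to prove (ii) for compactly supported $\psi$. Testing with $(u-\max_{\partial B_\rho}u)_+\one_{|x|>\rho}$ shows that this function vanishes, and the infimum is treated likewise. The first bound in \eqref{eq:crude} follows from this, \eqref{eq:circle}, \eqref{eq:stamp} and $\|\nabla u\|\le Cr^{2-2/p}\|f\|_p$. For the second, test with $\chi^2(u-\max_{\partial B_\rho}u)$, where $\chi=0$ on $B_\rho$ and $\chi=1$ off $B_{2\rho}$, and write the drift term in divergence form with stream function $\psi-c$.
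\end{proof}

We return to the random drift. A Cameron--Martin shift $\xi\to\xi+\chi$, with $\chi\in\dot H^1$, adds to $\omega$ the smooth field $h=\nabla^\perp U_\ell*\chi$, and $\|h\|\le C\|\nabla\chi\|$. Write $G^h$ for the Green operator of the drift $\omega+h$. By \eqref{eq:wente} and uniqueness, $G^h=G+G(h\cdot\nabla)G^h$. So $\langle g,Gf\rangle$ is Lipschitz and differentiable along such shifts, with Malliavin derivative
\begin{equation}\label{eq:mall}
\mathrm D\langle g,Gf\rangle=U_\ell*\{G^*g,Gf\}\in\dot H^{-1}.
\end{equation}
We use the following Gaussian inequalities (see \cite{Le}). For $2\le q<\infty$,
\begin{equation}\label{eq:poinc}
\E|Z-\E Z|^q\le C_q\,\E\|\mathrm DZ\|_{\dot H^{-1}}^q .
\end{equation}
Borell's inequality implies that, if $\PP(\mathcal S)\ge1/2$ and $a>0$, then
\begin{equation}\label{eq:borell}
\text{with probability at least }1-e^{-a^2},\quad\omega=\omega^0+h\ \text{ with }\ \omega^0\in\mathcal S,\ \|h\|\le Ca,
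\end{equation}
where $h$ is a shift as above. It also implies that a Lipschitz function of $\xi$ has Gaussian tails around its median.

\subsection{The mean of the Green operator}

The law of $\omega$ is invariant under translations, rotations and $\omega\to-\omega$. Hence $G^*$ has the law of $G$, and $\bar G=\E G$ is a Fourier multiplier $s(k)/|k|^2$ with $s$ real and radial. Define the reference diffusivity at scale $r$ by
\[
\sd(r)=\big(1+\nu^2+\log_+(r/\ell)\big)^{1/2},\qquad d=\sd(1).
\]

\begin{prop}\label{p:mean}
For almost every $k$, we have $C^{-1}\le s(k)\,\sd(1/|k|)\le C$.
\end{prop}

\begin{proof}
By scaling we may consider $1/2\le|k|\le1$. Let $\zeta$ be a real Schwartz function with spectrum in this shell and $\|\nabla\zeta\|=1$. We build an approximate solution from $\zeta$, going from coarse to fine scales.

Let $J\ge0$ be minimal with $2^J\ell\ge1$. Split $\omega$ into independent fields $\omega_{-1},\dots,\omega_J$, with spectra $\{|k|<1\}$, $\{2^j\le|k|<2^{j+1}\}$ for $0\le j<J$, and $\{|k|\ge2^J\}$. For $j\ge0$ we have $\omega_j=\nabla^\perp\psi_j$ with $\psi_j$ stationary and $\sigma_j^2:=\E\psi_j^2\le C$. Moreover $\sum_{j\le i<J}\sigma_i^2=(J-j)\log2+O(1)$. Put $\nu_J=\nu$ and $\nu_j=\nu_{j+1}+\sigma_j^2/(2\nu_{j+1})$. Then $\nu_j^2\asymp\nu^2+J-j$, so $\nu_0\asymp d$ and $\sum_j\nu_j^{-3}\le C$.

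The divergence-free fields $\phi_j=(-\nu_{j+1}\Delta)^{-1}\omega_j$ satisfy $\E|\phi_j|^2\le C4^{-j}\nu_j^{-2}$ and, by isotropy,
\begin{equation}\label{eq:iso}
\E\,\omega_j^a\phi_j^b=(\nu_j-\nu_{j+1})\delta_{ab},\qquad\E\,\nabla\phi_j^a\cdot\nabla\phi_j^b=\Big(\frac{\nu_j}{\nu_{j+1}}-1\Big)\delta_{ab},\qquad\E\,\phi_j^a\nabla\phi_j^b=0 .
\end{equation}
Define $v_0=\zeta$, $w_j=\phi_j\cdot\nabla v_j$ and $v_{j+1}=v_j+w_j$ for $0\le j<J$. The Schwartz function $v_j$ has spectrum in $\{|k|\le2^{j+1}\}$ and depends only on $\omega_0,\dots,\omega_{j-1}$, affinely on each of them.

Let $y_j=\nu_j\E\|\nabla v_j\|^2$ and $z_j=4^{-j}\E\|\nabla^2v_j\|^2$. Independence, \eqref{eq:iso} and the bound on the spectrum give
\[
\E\|w_j\|^2\le C4^{-j}\nu_j^{-3}y_j,\qquad y_{j+1}\le y_j+Cz_j,\qquad z_{j+1}\le\tfrac14z_j+C\nu_j^{-3}y_j .
\]
So $y_j+2Cz_j$ grows by a factor at most $1+C'\nu_j^{-3}$ at each step. Therefore $y_j\le Cd$ and $\sum_jz_j\le Cd$.

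Let $\omega_{<j}=\sum_{i<j}\omega_i$ and $\cL_j=-\nu_j\Delta-\omega_{<j}\cdot\nabla$. Leibniz' rule gives $\cL_{j+1}v_{j+1}-\cL_jv_j=-\nabla\cdot F_j$, with
\[
F_j=\nu_{j+1}\big(2(\nabla^2v_j)\phi_j-\phi_j\Delta v_j\big)+\omega_{<j}w_j+\big(\omega_j\otimes\phi_j-\E\,\omega_j\otimes\phi_j\big)\nabla v_j .
\]
Since $w_j$ is affine in the Gaussian field $\omega_i$, conditioning on the other fields gives $\E\|\omega_iw_j\|^2\le C4^i\E\|w_j\|^2$. Hence $\E\|F_j\|^2\le C(z_j+\nu_j^{-3}y_j)$. The $F_j$ are martingale differences, so they are orthogonal. Two terms remain, $\omega_{-1}\cdot\nabla\zeta=\nabla\cdot(\omega_{-1}\zeta)$ and $\omega_J\cdot\nabla v_J=-\nabla\cdot(\psi_J\nabla^\perp v_J)$, and their fluxes have mean square norm at most $Cd$. Altogether, with $f=-\Delta\zeta$,
\[
\cL v_J=\nu_0f-\nabla\cdot F,\qquad\E\|F\|^2\le Cd,\qquad\E v_J=\zeta .
\]
Let $S=\langle f,\bar Gf\rangle$. Then $1=\E\langle f,v_J\rangle=\nu_0S+\E\langle\nabla G^*f,F\rangle$, and the energy bound gives $|1-\nu_0S|\le C\sqrt{dS}$. So $dS\asymp1$. Since $\zeta$ was arbitrary, the claim follows.
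\end{proof}

\section{The generator equation at large scales}\label{s:gen}

The goals of this section are Proposition \ref{p:dipole} and Lemma \ref{l:berg}. We first work at unit scale, with $d$ large. Let $\mu(k)=d\,s(k)$ for $e^{-d}\le|k|\le e^d$ and $\mu(k)=1$ otherwise. By Proposition \ref{p:mean}, $\mu\asymp1$. Let $\tilde G$ be the multiplier $\mu(k)/(d|k|^2)$.

\subsection{Concentration}

For $1<p\le2$ and $\eps>0$, let $\cG_{p,\eps}$ be the event that
\[
\osc(G-\tilde G)f\le d^{-2+\eps}(\|f\|_1+\|f\|_p)\qquad\text{for all }f\in L^p_0(B_{d^{11}}),
\]
and that the same holds for $G^*$.

\begin{prop}\label{p:conc}
$\PP(\cG_{p,\eps})\to1$ as $d\to\infty$.
\end{prop}

\begin{proof}
Write $Z\prec d^{-\gamma}$ if $\|Z\|_{L^q(\PP)}\le C_{q,\eta}d^{-\gamma+\eta}$ for all $q<\infty$ and $\eta>0$. Call $f$ \emph{tame} if $f=\varrho_a(\cdot-x)-\varrho_b(\cdot-y)$ with $a^{\pm1},b^{\pm1},|x|,|y|\le d^A$. Estimates on tame functions are meant to hold uniformly, for each fixed $A$. By Proposition \ref{p:mean} and Fourier transformation, tame functions satisfy
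\begin{equation}\label{eq:tame}
\langle f,\bar Gf\rangle+\|\nabla\bar Gf\|+\osc\bar Gf\le Cd^{-1}\log d,\qquad\|\nabla\bar Gf\|_\infty\le Cd^A .
\end{equation}

\emph{Step 1: energy.} Let $f\ne0$ be tame and $Z=\langle f,Gf\rangle>0$. By \eqref{eq:mall}, \eqref{eq:wente} and the energy bound, $\|\mathrm DZ\|_{\dot H^{-1}}\le CZ$. So $\log Z$ is Lipschitz and $\|Z\|_{L^q(\PP)}\le C_q\E Z$. Hence $\|\nabla Gf\|\prec d^{-1/2}$. By \eqref{eq:poinc} and \eqref{eq:wente}, it follows that $\langle g,(G-\bar G)f\rangle\prec d^{-1}$ for tame $f,g$.

\emph{Step 2: from averages to oscillations.} Let $f$ be tame, $\phi=(G-\bar G)f$ and $\gamma\le2$. We claim that, if $\langle g,\phi\rangle\prec d^{-\gamma}$ for all tame $g$, then $\osc_B\phi\prec d^{-\gamma}$ on every disc $B=B_{d^A}$.

Let $a<\rho<1/2$ and $x\in B$. Apply \eqref{eq:circle} to $\phi-\varrho_a*\phi$, whose $L^2$ norm is at most $a\|\nabla\phi\|$. Inside the resulting circle, apply \eqref{eq:stamp} and the maximum principle to $Gf$, and the Lipschitz bound \eqref{eq:tame} to $\bar Gf$. This gives
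\[
\osc_B\phi\le\osc_{2B}(\varrho_a*\phi)+d^{C}\big(\rho+\sqrt{a/\rho}\big).
\]
Choose $\rho$ and $a$ to be negative powers of $d$ that make the last term at most $d^{-2}$. The increments of $\varrho_a*\phi$ have the form $\langle g,\phi\rangle$ with $g$ tame, and its Lipschitz constant is at most a power of $d$. A union bound over a net of polynomial cardinality proves the claim. In particular, by Step 1, \eqref{eq:tame} and Lemma \ref{l:green}(ii), $\osc Gf\prec d^{-1}$ for tame $f$.

\emph{Step 3: bootstrap.} Take $f_0=\varrho_a-\varrho_{1/a}$ with $a=d^{-A}$, and let $B=B_{1/a}$ and $\phi=(G-\bar G)f_0$. The function $\bar Gf_0$ is radial. Let $\tilde u$ be the continuous function that agrees with it on $B$ and is constant outside. By Lemma \ref{l:green}(ii), $\osc(Gf_0-\tilde u)=\osc_B\phi$. For tame $g$, the second bound in \eqref{eq:wente} gives
\[
\|\mathrm D\langle g,\phi\rangle\|_{\dot H^{-1}}\le C\osc(G^*g)\,\|\nabla\tilde u\|+C\osc_B(\phi)\,\|\nabla G^*g\| .
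\]
By \eqref{eq:poinc} and Step 2, $\osc_B\phi\prec d^{-\gamma}$ implies $\osc_B\phi\prec d^{-\min(2,\gamma+1/2)}$. Starting from $\gamma=1$ we reach $\gamma=2$. Finally, $\osc\phi\le\osc_B\phi+\E\osc_B\phi\prec d^{-2}$.

\emph{Step 4: general $f\in L^p_0(B_{d^{11}})$.} Normalize $\|f\|_1+\|f\|_p=1$ and write
\[
f=f_0*f+\varrho_{1/a}*f+(f-\varrho_a*f).
\]
Let $Z(x)=\osc(G-\bar G)f_0(\cdot-x)$, a stationary field. The first term contributes at most $\int|f|Z\le\|Z\|_{L^q(B_{d^{11}})}$ to $\osc(G-\bar G)f$, for any large $q$. By Step 3, this is at most $d^{-2+\eps/2}$ with probability tending to one.

The other two terms are bounded deterministically. As $|\varrho_{1/a}*f|\le Ca^3d^{11}$, the second contributes at most $Cad^{11}$ by \eqref{eq:crude}. The third has $L^p$ norm at most $2$ and $\dot H^{-1}$ norm at most $Ca^{2-2/p}$. By Poincar\'e's inequality on $B_{3d^{11}}$, \eqref{eq:circle} and \eqref{eq:stamp}, it contributes at most $C(d^{11}\rho^{-1}a^{2-2/p}+\rho^{2-2/p})$ for any $\rho<1/2$. Both are $O(d^{-2})$ for suitable $\rho$ and $A$. Lastly, the bound $|\hat f(k)|\le d^{11}|k|$ and the Hausdorff--Young inequality give $\osc(\bar G-\tilde G)f\le Ce^{-cd}$.
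\end{proof}

\subsection{Stability under shifts}

On $\cG_{p,\eps}$ we can control all shifts of the drift whose size is of order $d$. By \eqref{eq:borell}, this will give failure probabilities $e^{-Ad^2}$, which are powers of $\ell$.

\begin{lem}\label{l:shift}
Given $A\ge1$ there is $p>1$ such that, for all $R,\eps>0$ and large $d$, the following holds on $\cG_{p,\eps}$. Let $h=\nabla^\perp\chi$ with $\chi\in C_c^\infty(B_{d^{11}})$ and $\|h\|\le Ad$. Let $f\in L^2_0(B_R)$ with $\|f\|\le1$. Then $G^hf=w+\phi+z$, where $w=\tilde G(f+h\cdot\nabla w)$ and
\begin{gather*}
\|\nabla w\|\le Cd^{-1},\qquad\|h\cdot\nabla w\|_1+\|h\cdot\nabla w\|_p\le Cd^{-1}\|h\|,\qquad\osc\phi\le Cd^{-2+\eps},\\
\|\nabla z\|\le Cd^{-1+\eps},\qquad\inf_c\|z-c\|_{L^2(B_R)}\le Cd^{-3/2+2\eps}.
\end{gather*}
\end{lem}

\begin{proof}
We construct $w$ by an argument of Meyers type. By \eqref{eq:wente}, $\mathcal T=d^{-1}|\nabla|^{-1}(h\cdot\nabla)|\nabla|^{-1}$ is skew-adjoint on $L^2$, with norm at most $CA$. The same bound holds on $H^{1/2}$, because $\dot H^{1/2}\subset L^4$ and $L^{4/3}\subset\dot H^{-1/2}$. For small $\tau=\tau(A)>0$, the operator $1-\tau(\mu^{-1}-\mathcal T)$ is thus a strict contraction on $L^2$ and is bounded on $H^{1/2}$. By interpolation it is a strict contraction on $H^\sigma$, for some $\sigma=\sigma(A)\in(0,1/2)$. Put
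\[
w=d^{-1}|\nabla|^{-1}(\mu^{-1}-\mathcal T)^{-1}|\nabla|^{-1}f .
\]
Then $w=\tilde Gf^h$ with $f^h=f+h\cdot\nabla w$, and $\|\nabla w\|_{H^\sigma}\le C/d$. By the Sobolev and H\"older inequalities, the first two bounds hold with $1/p=1-\sigma/2$.

Since $f^h\in L_0^p(B_{d^{11}})$, the function $\phi=(G-\tilde G)f^h$ satisfies the third bound. We have $(\cL-h\cdot\nabla)(w+\phi)=f-h\cdot\nabla\phi$, so $z=G^h(h\cdot\nabla\phi)$. As $\|h\cdot\nabla\phi\|_{\dot H^{-1}}\le\|h\|\osc\phi\le Cd^{-1+\eps}$, the fourth bound follows.

These bounds give $\langle g,G^hg\rangle\le Cd^{-1+\eps}$ for every unit vector $g\in L^2_0(B_R)$. Therefore
\[
|\langle g,z\rangle|\le\|\nabla(G^h)^*g\|\,\|h\cdot\nabla\phi\|_{\dot H^{-1}}\le Cd^{-3/2+2\eps}.\qedhere
\]
\end{proof}

Let $\cG=\cG_{p,1/10}$, with $p$ given by Lemma \ref{l:shift} for $A=1$. We say that a sequence of operators $\cL_n$ \emph{approximates the Laplacian} if, on every disc, every harmonic polynomial is a uniform limit of $\cL_n$-harmonic functions. By Lemma \ref{l:compact}, bounded sequences of $\cL_n$-harmonic functions then have harmonic subsequential limits.

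\begin{lem}\label{l:approx}
Let $h_n=\nabla^\perp\chi_n$, with $\chi_n$ smooth and supported in a fixed disc, and let $\cL_n=-\nu_n\Delta-(\omega_n+h_n)\cdot\nabla$. Suppose that either
\begin{enumerate}
\item[(a)] $\omega_n\in\cG$ is a realization for a model $(\nu_n,U,\ell_n)$, with $d_n\to\infty$ and $\|h_n\|=o(d_n)$; or
\item[(b)] $\omega_n=0$ and $\|h_n\|=o(\nu_n)$.
\end{enumerate}
Then a subsequence of $\cL_n$ approximates the Laplacian.
\end{lem}

\begin{proof}
Consider (a). Along a subsequence, $\mu_n$ converges weak-$*$ to a radial function $\mu_\infty\asymp1$. Let $G_\infty$ be the multiplier $\mu_\infty/|k|^2$. For $f\in C_c^\infty$ of integral zero, $d_nG_nf\to G_\infty f$ locally uniformly, up to constants. So $G_\infty f$ inherits the exterior maximum principle of Lemma \ref{l:green}(ii). Take $f=-\Delta\varrho_a$. Then $G_\infty f=(\mathcal F^{-1}\mu_\infty)*\varrho_a$ is radial, hence constant outside $B_a$. Being in $L^2$, it vanishes there. As $a$ is arbitrary, $\mathcal F^{-1}\mu_\infty$ is supported at the origin. So $\mu_\infty$ is a bounded polynomial, that is, a constant.

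Let $H$ be a harmonic polynomial and $R>0$. Choose $\zeta\in C_c^\infty(B_{R+2})$ equal to $H$ on $B_{R+1}$, and put $f=-\mu_\infty^{-1}\Delta\zeta$. Then $H_n=d_nG_n^{h_n}f=d_n(w_n+\phi_n+z_n)$ is $\cL_n$-harmonic in $B_{R+1}$. By Lemma \ref{l:shift} we have $\int|k|^{-2}|\mathcal F(h_n\cdot\nabla w_n)|\,\dd k\to0$, so $d_n(w_n+\phi_n)\to\zeta$ locally uniformly, up to constants. Fix a small $\rho$. By \eqref{eq:circle}, each $x\in B_R$ is the centre of a circle of radius at most $2\rho$ on which $|d_nz_n-c_n|\le C_\rho d_n^{-1/10}$, where $c_n$ does not depend on $x$ or $\rho$. The maximum principle for $H_n$ gives $\osc_{B_R}(H_n-H)\le C\rho+o(1)$, as required.

In case (b), run the construction of Lemma \ref{l:shift} with $d=\nu_n$ and $\mu=1$. Then $G=\tilde G$, so $\phi=z=0$, and the same argument applies.
\end{proof}

\subsection{Regularity estimates}

\begin{prop}\label{p:holder}
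Let $\alpha\in(0,1)$. For $0<r\le\rho$ there is a function $\cX(r,\rho)$ of the restriction of the drift to $B_\rho$ such that, for every smooth divergence-free drift,
\begin{align}
\osc_{B_r}u&\le\cX(r,\rho)(r/\rho)^\alpha\osc_{B_\rho}u&&\text{if }\cL u=0\text{ in }B_\rho,\label{eq:in}\\
\osc_{|x|\ge\rho}u&\le\cX(r,\rho)(r/\rho)^\alpha\osc_{|x|\ge r}u&&\text{if }u=Gf,\ f\in L_0^\infty(B_r).\label{eq:out}
\end{align}
For all $q,A<\infty$ we have $\E\cX(r,\rho)^q\le C_q$ and, if $r\ge\ell$, $\PP(\cX(r,\rho)>C_A)\le e^{-A\sd(r)^2}$.
\end{prop}

\begin{proof}
Fix $\eps>0$ with $\alpha+\eps<1$. By Fourier series, a harmonic function on $B_M\setminus B_{1/M}$ with oscillation at most $1$ has oscillation at most $C/M$ on $\partial B_1$. Fix $M\ge2$ with $C/M<M^{-\alpha-\eps}$. Call a scale $R$ \emph{good} if every $\cL$-harmonic function $u$ on $B_{MR}\setminus B_{R/M}$ satisfies
\[
\osc_{\partial B_R}u\le M^{-\alpha-\eps}\osc_{B_{MR}\setminus B_{R/M}}u .
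\]
Let $n\ge0$ be maximal with $rM^{n+1}\le\rho$, or $n=0$ if there is no such integer. Let $\mathcal B$ be the number of bad scales among $rM,\dots,rM^n$. By the interior and exterior maximum principles, the oscillation does not increase across a bad scale. So \eqref{eq:in} and \eqref{eq:out} hold with $\cX=M^{2+\mathcal B-\eps n}$.

Let $\mathbb A=B_{2M}\setminus B_{1/(2M)}$. There are $c,d_0>0$ such that the scale $1$ is good for the drift $\omega+h$, with $h=\nabla^\perp\chi$ smooth, in each of the following cases:
\[
\text{(a) }d\ge d_0,\ \omega\in\cG,\ \|h\|_{L^2(\mathbb A)}\le cd;\qquad\text{(b) }\omega=0,\ \|h\|_{L^2(\mathbb A)}\le c\nu .
\]
Indeed, subtracting a constant from $\chi$ and cutting it off, we may assume that $\chi$ is supported in $\mathbb A$, at the price of a constant factor in $\|h\|$. A sequence of counterexamples would then contradict Lemmas \ref{l:approx} and \ref{l:compact} and the choice of $M$. The $L^2$ norm of a drift is scale invariant, so these criteria apply at every scale.

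By (b), a scale $R<\ell$ is good if $R\sup_{B_{2M\ell}}|\omega|$ is below a constant. The number of bad scales below $\ell$ is thus at most $C+C\log_+(\ell\sup_{B_{2M\ell}}|\omega|)$, which has all exponential moments.

Among the scales $R\ge\ell$, all but a bounded number satisfy $\sd(R)\ge d_0$ and fail the rescaled event $\cG$ with probability at most $\eps/2$, by Proposition \ref{p:conc}. Let $\mathcal B'$ count the bad scales among these. By Markov's inequality, the event $\mathcal S$ that at most $\eps n$ of them fail $\cG$ has probability at least $1/2$. Suppose that $\omega=\omega^0+h$ with $\omega^0\in\mathcal S$, and that $\mathcal B'\ge\eps n+y$ with $y\ge1$. By (a), $\|h\|_{L^2(R\mathbb A)}>c\,\sd(R)$ for at least $y$ scales $R$. These annuli have bounded overlap, so $\|h\|^2\ge c'y(\sd(r)^2+y)$. Hence \eqref{eq:borell} gives
\[
\PP(\mathcal B'\ge\eps n+y)\le\exp\big(-c''y(\sd(r)^2+y)\big).
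\]
Both probabilistic claims follow.
\end{proof}

Let $P_j$, $j\in\mathbb Z$, be a smooth radial Littlewood--Paley decomposition, with $P_j$ supported at frequencies $1/2\le2^j|k|\le2$. Thus $2^j$ is a length scale. For a function $\varphi$, write $\varphi_j=4^{-j}\varphi(2^{-j}\cdot)$.

\begin{prop}\label{p:dipole}
Let $\varphi$ be a Schwartz function of integral zero, $\alpha\in(0,1)$ and $\eta>0$. For all $j,m\in\mathbb Z$,
\[
\|P_jG\varphi_m\|\le w_{mj}(\eta+Z_{mj}),\qquad\text{where }w_{mj}=2^j\min(1,2^{m-j})^\alpha,
\]
and $Z_{mj}\ge0$ satisfies $\|Z_{mj}\|_{L^4(\PP)}\le C\min(1,\ell2^{-m})$.
\end{prop}

\begin{proof}
Say that $Z\ge0$ is \emph{small at scale $r$} if $\|(Z-\eta)_+\|_{L^4(\PP)}\le C_\eta\min(1,\ell/r)$ for every $\eta>0$. This property is preserved by sums with summable coefficients and by decreasing $r$. We can write $\varphi=\sum_{n\ge0}c_nf_n$ with $\int f_n=0$, $|f_n|\le4^{-n}\one_{B_{2^n}}$ and $|c_n|\le C4^{-n}$. By scaling, it therefore suffices to take $u=Gf$ with $\int f=0$ and $|f|\le\one_{B_1}$, and to show that $\|P_ju\|/w_{0j}$ is small at scale $1$. By the Bernstein and Young inequalities,
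\[
\|P_ju\|\le C2^j\|P_j\nabla u\|\le C\|\nabla u\|_{L^1(B_{2^j})}+C2^j\|\nabla u\|_{L^2(|x|>2^j)}.
\]
Decomposing the first term dyadically, we see that it is enough to prove that
\[
Z(\rho)=(1+\rho)^\alpha\|\nabla u\|_{L^2(|x|>\rho)}
\]
is small at scale $1$, uniformly in $\rho\ge0$.

Fix $\max(\alpha,1/2)<\alpha_1<\alpha_2<1$ and let $\cX$ correspond to $\alpha_2$. For $\rho\ge4$, \eqref{eq:crude} and \eqref{eq:out} give
\begin{equation}\label{eq:decay}
\|\nabla u\|_{L^2(|x|>\rho)}\le C(1+\Theta(\rho))\,\cX(2,\rho/2)\,\rho^{-\alpha_2}\osc_{|x|\ge2}u .
\end{equation}
The variable $\Theta(\rho)$ has mean at most $C(1+\log_+(\rho/\ell))^{1/2}$. By Poincar\'e's inequality on $B_\rho$, it is a $C$-Lipschitz function of $\xi$. Also $\osc u+\|\nabla u\|\le C$. Hence $\|Z(\rho)\|_{L^8(\PP)}\le C(1+\log_+(1/\ell))^{1/2}\le Cd$. This settles the case where $\ell$ is bounded below. For small $\ell$, the number $d$ is large and $e^{-d^2}\le\ell$. By H\"older's inequality, it then suffices to show that $Z(\rho)\le Cd^{-c}$ outside an event of probability $Ce^{-9d^2}$.

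Let $\eps>0$ be small and $R=d^{10}$. By \eqref{eq:borell} and Propositions \ref{p:conc} and \ref{p:holder}, outside such an event we have
\[
\Theta(\rho)\le Cd(1+\log_+\rho)^{1/2},\qquad\cX(2,\rho/2)+\cX(1,R)\le C,\qquad\omega=\omega^0+h,
\]
with $\omega^0\in\cG_{p,\eps}$ and $\|h\|\le Cd$. The conditions involving $\rho$ are only imposed if $\rho\ge4$. Cutting off the stream function of $h$, after subtracting its mean on $B_{2R}$, we get $h_1$ supported in $B_{2R}$, with $h_1=h$ on $B_R$ and $\|h_1\|\le Ad$. The constant $A$ does not depend on $p$, so we can choose $p$ by Lemma \ref{l:shift}.

Let $u_1$ be the solution with source $f$ and drift $\omega^0+h_1$. This drift equals $\omega$ on $B_R$, so \eqref{eq:out} gives $\osc_{|x|\ge R}u_1\le Cd^{-5}$. As $u-u_1=G((h-h_1)\cdot\nabla u_1)$, we get $\|\nabla(u-u_1)\|\le Cd^{-4}$. By Lemma \ref{l:shift}, $u$ is then the sum of a function of oscillation $O(d^{-2+\eps})$ and a function of $\dot H^1$ norm $O(d^{-1+\eps})$. Using \eqref{eq:circle} and Lemma \ref{l:green}, we conclude that $\osc_{|x|\ge2}u$ and $\|\nabla u\|^2$ are both at most $Cd^{-1+\eps}$. With \eqref{eq:decay}, this gives
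\[
\|\nabla u\|_{L^2(|x|>\rho)}\le Cd^\eps\min\big(d^{-1/2},(1+\rho)^{-\alpha_1}\big).
\]
Hence $Z(\rho)\le Cd^{\eps-(1-\alpha/\alpha_1)/2}$, and the exponent is negative for small $\eps$.
\end{proof}

\begin{lem}\label{l:berg}
Let $B$ be a disc and $\zeta\in C_c^\infty(B)$. Let $\Pi$ be the orthogonal projection of $L^2(B)$ onto the $\cL$-harmonic functions. Then $\|\Pi\Delta\zeta\|_{L^2(B)}\to0$ in probability as $d\to\infty$.
\end{lem}

\begin{proof}
We may take $B=B_1$. Let $\cX_x$ be the variable of Proposition \ref{p:holder} for $\alpha=3/4$ and discs centred at $x$. Let $\cX_*$ be the supremum of $1+2^{-i/4}\cX_x(2^{-i},2^{-j})$ over $0\le j\le i$ and $x\in2^{-i-1}\mathbb Z^2\cap B$. A union bound shows that $\cX_*$ has bounded moments.

If $u$ is $\cL$-harmonic in $B$, $B_\rho(x)\subset B$ and $r\le\rho/16$, then \eqref{eq:in} gives
\[
|u(x)|\le Cr^{-1}\|u\|_{L^2(B)}+C\cX_*r^{1/2}\rho^{-3/4}\sup_{B_\rho(x)}|u| .
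\]
For a disc $B'\Subset B$, take $\rho=\frac12\operatorname{dist}(x,\partial B')$ and $r=c\,\cX_*^{-2}\rho^{3/2}$ with $c$ small. Then $S=\sup_{B'}\operatorname{dist}(\cdot,\partial B')^{3/2}|u|$ satisfies $S\le C\cX_*^2\|u\|_{L^2(B)}+S/2$.

Now take any realizations in $\cG\cap\{\cX_*\le A\}$ with $d_n\to\infty$, and any $\cL_n$-harmonic unit vectors $u_n\in L^2(B)$. We have shown that the $u_n$ are locally uniformly bounded. By Lemmas \ref{l:approx} and \ref{l:compact}, $\langle\Delta\zeta,u_n\rangle\to0$. So $\|\Pi\Delta\zeta\|_{L^2(B)}\to0$ uniformly on $\cG\cap\{\cX_*\le A\}$. This event has probability close to one when $A$ and $d$ are large.
\end{proof}

\section{Comparison of two models}\label{s:comp}

We say that two models are \emph{matched at scale $T$} if
\begin{equation}\label{eq:match}
\int_{1\le T|k|\le2}\big(s(k)-s'(k)\big)\,\dd k=0 .
\end{equation}
This is a single scalar condition. By Lemma \ref{l:green}(i), its left-hand side is continuous in $\nu,\nu',\ell,\ell'$.

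\subsection{Operator estimates}

From now on $\varphi$ is the kernel of $P_0$, and $\varphi_j^x=\varphi_j(\cdot-x)$. For a stationary random operator $K$, set
\[
K_{ij}(x,y)=\langle\varphi_i^x,K\varphi_j^y\rangle,\qquad[K]_{ij}^2=\E\int|K_{ij}(0,y)|^2\dd y=\E\int|K_{ij}(x,0)|^2\dd x .
\]
Let $\cO_R(z)$ be the supremum of $\langle g,Kf\rangle$ over unit vectors $f\in L^2_0(B_R)$ and $g\in L^2_0(B_R(z))$. Then
\begin{equation}\label{eq:local}
R^{-2}\,\E\cO_R(0)^2+R^{-4}\int\E\cO_R(z)^2\dd z\le C\Big(\sum_{i,j}\min(1,2^{-i}R)\min(1,2^{-j}R)[K]_{ij}\Big)^2 .
\end{equation}
To see this, bound the contribution of each block by the $L^2$ norm of $K_{ij}$ on $B_R(z)\times B_R$. If $2^i>R$ or $2^j>R$, first use $\int g=0$ or $\int f=0$, and the Poincar\'e and Bernstein inequalities in the corresponding variable.

We take $K=G-G'$ and $\bar K=\E K$. Proposition \ref{p:dipole} gives the a priori bound $[K]_{ij}\le C2^{i\wedge j}$. The next theorem shows that matching improves it, on the diagonal, by almost a full power of the scale.

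\begin{thm}\label{th:comp}
Let $\kappa\in(0,1/4)$. Suppose that $\ell,\ell'\le1$ and that the models are matched at a scale $T\ge1$. Put $W(r)=\max(r^\kappa,T^{\kappa-3/4}r^{3/4})$. Then
\[
\Lambda:=\sup_{i,j\in\mathbb Z}\frac{[K]_{ij}}{W(2^i)W(2^j)}\le C,
\]
with $C$ independent of $T$. In particular, $\E\cO_R(0)\le CR^{1+2\kappa}$ for $1\le R\le T$.
\end{thm}

By the a priori bound, $\Lambda$ is finite. We first estimate the fluctuation of $K$, which does not require matching.

\begin{lem}\label{l:fluct}
For every $\eta>0$ there is $C_\eta$ such that $[K-\bar K]_{ij}\le(\eta\Lambda+C_\eta)W(2^i)W(2^j)$ for all $i,j$.
\end{lem}

\begin{proof}
Let $v=G^*\varphi_i^x$ and $u=G\varphi_j^y$, and define $v',u'$ in the same way. By \eqref{eq:mall},
\begin{equation}\label{eq:DK}
\mathrm DK_{ij}(x,y)=U_\ell*\big(\{v-v',u\}+\{v',u-u'\}\big)+(U_\ell-U'_{\ell'})*\{v',u'\}.
\end{equation}
For an $\dot H^{-1}$-valued kernel $F$, put $\tn F^2=\E\int\|F(0,y)\|_{\dot H^{-1}}^2\dd y$. By \eqref{eq:poinc}, $[K-\bar K]_{ij}\le C\tn{\mathrm DK_{ij}}$. Expand each bracket in the pieces $v_l=P_lv$, $u_m=P_mu$; the expansion converges by \eqref{eq:wente}. We use Proposition \ref{p:dipole} with $\alpha=1-\kappa/2$, for $\varphi$ and its first derivatives.

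If $l\le m$, the second bound in \eqref{eq:wente} and stationarity give
\[
\tn{\{(v-v')_l,u_m\}}^2\le\E[I_1^2I_2^2],\qquad I_1^2=\int|K_{il}(x,0)|^2\dd x,\qquad I_2=\|P_jG^*\nabla\varphi_m\| .
\]
Here $\|I_1\|_{L^2(\PP)}=[K]_{il}$, $\|I_1\|_{L^4(\PP)}\le Cw_{li}$ and $I_2\le2^{-m}w_{mj}(\eta+Z_{mj})$. If $l>m$, we put the derivative on $(v-v')_l$ instead. Both bounds on $I_1$ then gain a factor $C2^{-l}$, the first by Bernstein's inequality, while $I_2$ loses the factor $2^{-m}$. In both cases
\[
\tn{\{(v-v')_l,u_m\}}\le C2^{-(l\vee m)}w_{mj}\big(\eta[K]_{il}+C_\eta w_{li}\min(1,2^{-m})\big).
\]
The second bracket in \eqref{eq:DK} satisfies the symmetric bound. For the third, the symbol of $U_\ell-U'_{\ell'}$ is $O(\min(1,|k|))$, and $\{v_l',u_m'\}$ has spectrum in $\{|k|\le C2^{-(l\wedge m)}\}$. So its contribution is at most a constant times
\[
e_{lm}=2^{-(l\vee m)}w_{li}\,w_{mj}\min(1,2^{-(l\wedge m)}).
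\]

It remains to sum over $l,m$. From $w_{mj}\le2^{\kappa j+(1-\kappa)m}$ we get
\[
\sum_{l,m}e_{lm}\le C2^{\kappa(i+j)}\sum_m2^{(1-2\kappa)m}\min(1,2^{-m})\le CW(2^i)W(2^j).
\]
This covers all terms that do not contain $K$. Next, $w_{mj}\le2^{(1-\beta)j+\beta m}$ for $\beta=\alpha$ and for $\beta=1-\alpha$, so
\[
\sum_m2^{-(l\vee m)}w_{mj}\le C\min\big(2^{(1-\alpha)(j-l)},2^{\alpha(j-l)}\big).
\]
Also $W(2^l)/W(2^j)\le\max(2^{\kappa(l-j)},2^{3(l-j)/4})$, and $1-\alpha<\kappa<3/4<\alpha$. Hence
\[
\sum_{l,m}2^{-(l\vee m)}w_{mj}[K]_{il}\le C\Lambda W(2^i)W(2^j).
\]
Renaming $\eta$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:comp}}

The last assertion follows from the first and \eqref{eq:local}. Suppose, for a contradiction, that $\Lambda_n\to\infty$ along a sequence of pairs of models matched at scales $T_n$.

\emph{Step 1: rescaling.} By Lemma \ref{l:fluct}, the fluctuations contribute $o(\Lambda_n)$ to the supremum. So there are $i,j$ with $[\bar K]_{ij}\ge\frac12\Lambda_nW(2^i)W(2^j)$. Since $\bar K$ is a Fourier multiplier, $|i-j|\le1$. Put $L_n=2^i$. The a priori bound gives $\Lambda_n\le CL_n^{1-2\kappa}$, so $L_n\to\infty$. We measure lengths in units of $L_n$. Both models then have $d\to\infty$.

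Let $K^n$ be the difference of the rescaled Green operators, multiplied by $L_n/(\Lambda_nW(L_n)^2)$. Let $W_n(r)=W(L_nr)/W(L_n)\le\max(r^\kappa,r^{3/4})$. Uniformly in $i,j$,
\begin{equation}\label{eq:resc}
[K^n]_{ij}\le W_n(2^i)W_n(2^j),\qquad[K^n-\bar K^n]_{ij}\le o(1)\,W_n(2^i)W_n(2^j).
\end{equation}
Write the multiplier of $\bar K^n$ as $\sigma_n(k)/|k|^2$. By Plancherel, for all $r>0$,
\begin{equation}\label{eq:sigma}
\Big(r^2\int_{1/2\le r|k|\le2}\sigma_n^2\Big)^{1/2}\le C\,\frac{W_n(r)^2}r,\qquad\int_{1/2\le|k|\le2}\sigma_n^2\ge c>0 .
\end{equation}
Along a subsequence, $\sigma_n$ converges weakly in $L^2_{\rm loc}(\R^2\setminus\{0\})$ to a radial function $\sigma$.

\emph{Step 2: locality.} Fix $a>0$. Let $f=\Delta\varrho_a$, $f^z=f(\cdot-z)$ and $\Gamma_n(z)=\langle f^z,\bar K^nf\rangle$. Take $|z|>2a$. Let $\tilde f$ be $f$ minus its projection onto the $\cL^*$-harmonic functions in $L^2(B_a)$. Let $\tilde g$ be $f^z$ minus its projection onto the $\cL'$-harmonic functions in $L^2(B_a(z))$. Both have integral zero, since constants are harmonic. The function $G^*\tilde g$ is $\cL^*$-harmonic in $B_a$, and $G'\tilde f$ is $\cL'$-harmonic in $B_a(z)$. So we have the exact identities
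\[
\langle\tilde g,G\tilde f\rangle=\langle\tilde g,G'\tilde f\rangle=0,\qquad\text{hence}\qquad\langle\tilde g,K^n\tilde f\rangle=0 .
\]
By Lemma \ref{l:berg} and stationarity, there are $\eta_n\to0$, independent of $z$, such that $|\langle f^z,K^nf\rangle|\le\eta_n\cO_a(z)$ with probability at least $1/2$. Here $\cO_a$ refers to $K^n$. Therefore
\[
\Gamma_n(z)^2\le4\eta_n^2\,\E\cO_a(z)^2+4\,\E\langle f^z,(K^n-\bar K^n)f\rangle^2 .
\]
Apply \eqref{eq:local} to $K^n$ and to $K^n-\bar K^n$. By \eqref{eq:resc}, $\int_{|z|>2a}\Gamma_n^2\to0$.

\emph{Step 3: the limit.} We have $\hat\Gamma_n=|k|^2\hat\varrho_a^2\sigma_n$, so $\Gamma_n$ is bounded in $H^1$ by \eqref{eq:sigma}. By Step 2 and Rellich's theorem, $\Gamma_n$ converges strongly in $L^2$, and the limit $\mathcal F^{-1}(|k|^2\hat\varrho_a^2\sigma)$ is supported in $\overline{B_{2a}}$. For small $a$, this shows that $\sigma_n\to\sigma$ strongly on $\{1/2\le|k|\le2\}$. Thus $\sigma\ne0$.

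Letting $a\to0$, we find that $\mathcal F^{-1}(|k|^2\sigma)$ is supported at the origin. So $|k|^2\sigma$ is a polynomial in $|k|^2$. By \eqref{eq:sigma}, the mean square size of $\sigma$ on dyadic shells is $O(|k|^{-1/2})$ near $0$ and $O(|k|^{1-2\kappa})$ at infinity. Hence $\sigma$ is a nonzero constant.

We may assume that $T_n/L_n$ converges in $[0,\infty]$. If the limit is $\infty$, then $W_n(r)\to r^\kappa$, and letting $r\to\infty$ in \eqref{eq:sigma} gives $\sigma=0$. If it is $0$, then $W_n(r)\to r^{3/4}$, and letting $r\to0$ gives $\sigma=0$. If it is finite and positive, then \eqref{eq:match} passes to the limit and again gives $\sigma=0$. This contradiction proves the theorem.\qed

\subsection{Back to real time}

We write $O(t^{-\infty})$ for a quantity that is $O(t^{-n})$ for every $n$.

\begin{prop}\label{p:time}
Let $\eps>0$ and $A\ge1$. Let $t$ be large, with $t^{-A}\le\ell,\ell'\le1$ and $\nu,\nu'\le\log t$. Then
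\begin{equation}\label{eq:tail}
\mathbf E\big[|X(t)|^q\,\one_{|X(t)|>t^{1/2+\eps}}\big]=O(t^{-\infty})\qquad\text{for every }q\ge0 .
\end{equation}
If the models are matched at some scale $T\ge t$, then
\[
\E\|p_t-p_t'\|_1+|D(t)-D'(t)|\le Ct^{-1/2+\eps}.
\]
\end{prop}

\begin{proof}
It suffices to prove the bounds at time $2t$, with a fixed multiple of $\eps$ in place of $\eps$. Take $\eps$ small, $R=t^{1/2+\eps}$ and $S=t^{\eps/2}$. Outside an event of probability $O(t^{-\infty})$, both models satisfy $|\psi-\psi(0)|\le S$ and $|\omega|\le t^{A+1}$ on $B_{5R}$. We assume these bounds. On $B_{5R}$, $\cL$ is then a divergence-form operator with coefficients bounded by $2S$ and symmetric part $-\nu\Delta$. Let $Q_s$ be its Dirichlet semigroup, with kernel $q_s$.

We need three standard estimates. The form of $\cL$ is sectorial, with the tangent of the angle at most $CS$. So
\begin{equation}\label{eq:sect}
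\|\cL Q_sf\|\le CSs^{-1}\|f\|,\qquad\|\nabla Q_sf\|^2\le CSs^{-1}\|f\|^2 .
\end{equation}
Nash's inequality gives $q_t\le C/t$, hence $\|Q_t\|_{\rm HS}\le CR/\sqrt t$. Lastly, if $|\nabla\theta|\le1/(S\sqrt t)$, differentiating $\|e^\theta Q_sf\|^2$ gives Davies' bound
\[
\sup_{s\le2t}\|e^\theta Q_sf\|^2+\int_0^{2t}\|e^\theta\nabla Q_sf\|^2\dd s\le C\|e^\theta f\|^2 .
\]
Since $R/(S\sqrt t)=t^{\eps/2}$, both $Q_sf$ and $\nabla Q_sf$ are $O(t^{-\infty})\|f\|$, in these norms, at distance at least $R/4$ from the support of $f$.

Let $\chi_0$ be a cutoff between $B_{R/2}$ and $B_R$. Then $\partial_s\langle\chi_0,Q_s^*\one_{B_{R/4}}\rangle=-\langle\cL\chi_0,Q_s^*\one_{B_{R/4}}\rangle=O(t^{-\infty})$, so
\begin{equation}\label{eq:mass}
\int_{B_{R/4}}\Big(1-\int_{B_R}q_{2t}(x,y)\dd y\Big)\dd x=O(t^{-\infty}).
\end{equation}
By spatial stationarity, $\mathbf P(|X(2t)|>2R)=O(t^{-\infty})$. All moments of $X(2t)$ are polynomially bounded, because $\omega(X(s))$ has the law of $\omega(0)$. This proves \eqref{eq:tail}.

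Now let $f,g\in L^2(B_{2R})$ be unit vectors and let $\chi$ be a cutoff between $B_{3R}$ and $B_{4R}$. Put $u_s=\chi Q_s'f$ and $v_s=\chi Q^*_{t-s}g$. By Davies' bound, the terms containing derivatives of $\chi$ are $O(t^{-\infty})$ in $L^2([0,t]\times\R^2)$. Differentiating $\langle v_s,u_s\rangle$, we get
\[
\langle g,(Q'_t-Q_t)f\rangle=\int_0^t\langle v_s,(\cL-\cL')u_s\rangle\dd s+O(t^{-\infty}).
\]
By the second bound in \eqref{eq:sect}, the integrand is at most $CS^2/\sqrt{s(t-s)}$. We use this for $s\notin[1,t-1]$. For the other $s$ we use the identity
\[
\langle v_s,(\cL-\cL')u_s\rangle=-\langle\cL^*v_s,K\cL'u_s\rangle,\qquad\text{where }\cL^*v_s,\ \cL'u_s\in L^2_0(B_{4R}),
\]
and the first bound in \eqref{eq:sect}. This gives
\[
\|\one_{B_{2R}}(Q_t-Q_t')\one_{B_{2R}}\|_{L^2\to L^2}\le Z:=CS^2\big(t^{-1/2}+t^{-1}\cO_{4R}(0)\log t\big).
\]
By Theorem \ref{th:comp} with $\kappa=\eps$, we have $\E Z\le Ct^{-1/2+5\eps}$.

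Write $Q_{2t}-Q_{2t}'=Q_t(Q_t-Q_t')+(Q_t-Q_t')Q_t'$ and restrict to $B_R\times B_R$. By Davies' bound, inserting $\one_{B_{2R}}$ between the factors costs $O(t^{-\infty})$ in Hilbert--Schmidt norm. Hence $\|q_{2t}-q'_{2t}\|_{L^2(B_R\times B_R)}\le Ct^\eps Z$. The full transition densities dominate $q,q'$. So, by \eqref{eq:mass} and Cauchy--Schwarz, their $L^1$ distance, averaged over starting points in $B_{R/4}$, is at most $Ct^\eps Z$. Stationarity gives $\E\|p_{2t}-p_{2t}'\|_1\le Ct^{-1/2+6\eps}$. The bound on $D-D'$ follows from this and \eqref{eq:tail}.
\end{proof}

\section{Proofs of Theorems \ref{th:main} and \ref{th:univ}}\label{s:proof}

Let $U^0$ be the standard Gaussian density. By scaling and a time change, the diffusion coefficient of the model $(\nu,U^0,\ell)$ has the form
\[
D(t)=\nu\,\Phi(\nu^{-2},\nu t/\ell^2).
\]
Lemma \ref{l:pert} provides the expansion $\Phi(g,\tau)\approx1+\sum_nc_n(\tau)g^n$. For an integer $N\ge1$ and $h\in[0,1]$, set
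\[
Y_N(g,h)=\frac1g\Big(1+\sum_{n=1}^Nc_n(e^{N+h})g^n\Big)^2 .
\]
By that lemma there is an absolute constant $\rho>0$ with the following properties. On the complex disc $\{|g|\le4\rho/N\}$, the map $g\mapsto1/Y_N(g,0)$ is analytic and injective, its image contains $\{|x|\le2\rho/N\}$, and $|\partial_hY_N|+|\partial_h^2Y_N|\le CN$. Let $g_N$ be the inverse map, and define
\[
\beta_N(x)=\partial_hY_N(g_N(x),0),\qquad|x|\le2\rho/N .
\]
This function is analytic, real on the real axis and bounded by $CN$. Moreover $\beta_N(0)=2e^Nc_1'(e^N)\to1/2$.

\begin{proof}[Proof of Theorem \ref{th:main}, with $\delta$ depending on the model]
Fix a model $\fm$ and put $Y(t)=D(t)^2$. Constants may now depend on $\fm$.

\emph{Step 1: a flow equation.} We claim that there is $\gamma>0$ such that the following holds for every $A\ge2$. If $N$ is large and $N\le\gamma\log t\le AN$, then $Y(t)\ge2N/\rho$, $Y(t)\asymp\log t$ with constants independent of $A$, and
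\begin{equation}\label{eq:flow}
Y(te^h)-Y(t)=h\,\beta_N(1/Y(t))+O\big(Nh^2+e^{-N/3}\big),\qquad0\le h\le1 .
\end{equation}

For $\nu'\in[1,\log t]$, consider $\fm'=(\nu',U^0,\ell')$ with $\ell'^2=\nu'te^{-N}$, and let $T=e^{N+1}\ell'$. By Proposition \ref{p:mean}, on the shell in \eqref{eq:match} we have $s\asymp(\log t)^{-1/2}$ and $s'\asymp(\nu'^2+N)^{-1/2}$. If $\gamma$ is small, then $s'>s$ for $\nu'=1$, while $s'<s$ for $\nu'=\log t$. So the two models are matched at scale $T$ for some $\nu'$, and $g:=\nu'^{-2}\asymp1/\log t$. In particular $Ng\le C\gamma$.

In units of $\ell'$, the time $te^h$ becomes $e^{N+h}/\nu'$ and the matching scale becomes $e^{N+1}$. Since $\nu'^2\asymp\log t\le AN/\gamma$, Proposition \ref{p:time} applies for large $N$. Together with Lemma \ref{l:pert}, it gives, for small $\gamma$,
\[
Y(te^h)=g^{-1}\Phi(g,e^{N+h})^2+O(e^{-2N/5})=Y_N(g,h)+O(e^{-2N/5}).
\]
The claim follows from Taylor's formula in $h$ and Cauchy's estimate for $\beta_N'$.

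\emph{Step 2: the universal function.} Apply Step 1 to the fixed model $(1,U^0,1)$, with both $N$ and $N+1$, and with $h=e^{-N/6}$. If $A$ is large, the values of $1/Y(t)$ for the admissible $t$ cover an interval $[a/N,2a/N]$, where $a\in(0,\rho/2)$ does not depend on $N$. On this interval, \eqref{eq:flow} gives $|\beta_{N+1}-\beta_N|\le Ce^{-N/7}$. The difference is analytic and bounded by $CN$ on $\{|x|\le3\rho/(2N)\}$. The two-constants theorem, in the variable $Nx$, provides an absolute $\delta_1>0$ such that
\begin{equation}\label{eq:incr}
|\beta_{N+1}(x)-\beta_N(x)|\le Ce^{-2\delta_1N}\qquad\text{for all complex }|x|\le\rho/N .
\end{equation}
By telescoping and Schwarz' lemma, $|\beta_N(x)-\beta_N(0)|\le C|x|$ on this disc. So for large $N$ the functions $\theta_N=1/\beta_N=\sum_n\theta_{N,n}x^n$ are bounded there, and satisfy \eqref{eq:incr} on $\{|x|\le\rho/(2N)\}$. Cauchy's estimate and $N^ne^{-\delta_1N}\le\delta_1^{-n}n!$ show that the limits $\theta_{\infty,n}=\lim_N\theta_{N,n}$ exist, with
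\begin{equation}\label{eq:gevrey}
|\theta_{N,n}|\le C(N/\rho)^n,\qquad|\theta_{\infty,n}|\le C^{n+1}n!,\qquad|\theta_{\infty,n}-\theta_{N,n}|\le C^{n+1}n!\,e^{-\delta_1N}.
\end{equation}
We have $\theta_{\infty,0}=2$. Define $\Psi$ by \eqref{eq:Psi}, with a small absolute constant $c$ and
\[
b_0=\theta_{\infty,1},\qquad b(u)=-\sum_{n\ge2}\frac{\theta_{\infty,n}}{(n-1)!}u^{n-2}.
\]
For $y\ge2N/\rho$,
\begin{align*}
\Psi'(y)&=\theta_{\infty,0}+\frac{\theta_{\infty,1}}y+\int_0^ce^{-uy}\sum_{n\ge2}\frac{\theta_{\infty,n}u^{n-1}}{(n-1)!}\dd u,\\
\theta_N(1/y)&=\theta_{N,0}+\frac{\theta_{N,1}}y+\int_0^\infty e^{-uy}\sum_{n\ge2}\frac{\theta_{N,n}u^{n-1}}{(n-1)!}\dd u .
\end{align*}
By \eqref{eq:gevrey}, the part $u>c$ of the second integral is $O(e^{-cN/\rho})$, and the remaining terms differ by $O(e^{-\delta_1N})$. So there is an absolute $\delta_2>0$ such that
\begin{equation}\label{eq:inverse}
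\Psi'(y)\,\beta_N(1/y)=1+O(e^{-\delta_2N})\qquad\text{for }y\ge2N/\rho .
\end{equation}

\emph{Step 3: integration.} Return to $\fm$, and let $E(t)=\Psi(Y(t))-\log t$. For large $t$ take $N=\lfloor\gamma\log t\rfloor$. The functions $\Psi'$ and $\Psi''$ are bounded at infinity. By \eqref{eq:flow} and \eqref{eq:inverse}, for $t'\in[t,et]$ and $0\le h\le e^{-N/6}$,
\[
|E(t'e^h)-E(t')|\le C\big(he^{-\delta_2N}+Ne^{-N/3}\big).
\]
Any time in $[t,et]$ is reached from $t$ in $\lceil e^{N/6}\rceil$ such steps. So $\osc_{[t,et]}E\le Ct^{-\delta}$ for some $\delta>0$. Summing over the intervals $[e^nt,e^{n+1}t]$, we find that $E$ has a limit, which we call $-\log t_0$, and that \eqref{eq:intro} holds. Since $\Psi'\to2$, this gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:univ}, and end of the proof of Theorem \ref{th:main}]
Let $t_0(\fm)=t_0(\fm')=t_0$, and put $\fm'_\theta=(\nu',U',\theta\ell')$. By Proposition \ref{p:mean}, for $T$ large, the left-hand side of \eqref{eq:match} for $\fm$ and $\fm_\theta'$ has opposite signs at $\theta=T^{-A}$ and at $\theta=T^{1-\gamma}$, provided $A$ is large and $\gamma$ is small. So these models are matched at scale $T$ for some $\theta=\theta_T$ in between.

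Let $L=\max(\ell,\theta_T\ell')$, so that $T/L\ge cT^\gamma$. Apply Proposition \ref{p:time} in units of $L$, at the time $t=TL$. The two diffusion coefficients differ by a negative power of $T$, and both are $O(\sqrt{\log T})$. Both $t$ and $t/\theta_T^2$ tend to infinity, so \eqref{eq:intro} gives
\[
\log(t/t_0)-\log\big(t/(\theta_T^2t_0)\big)\to0 .
\]
Hence $\theta_T\to1$.

Now fix a large $t$. Proposition \ref{p:time}, in units of $2\max(\ell,\ell')$, gives the first bound in \eqref{eq:univ} for $\fm$ and $\fm'_{\theta_T}$, uniformly in large $T$. As $T\to\infty$ the drifts converge locally uniformly, so the quenched laws converge weakly. Lower semicontinuity of total variation and Fatou's lemma give the bound for $\fm$ and $\fm'$. The second bound follows from the first and \eqref{eq:tail}.

Finally, every model has the same $t_0$ as some dilate of $(1,U^0,1)$. By \eqref{eq:univ}, the exponent $\delta$ in Theorem \ref{th:main} can therefore be taken independent of the model.
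\end{proof}

\begin{proof}[Proof of the optimality statement in Theorem \ref{th:univ}]
Suppose that $\E\|p_t-p_t'\|_1=O(t^{-1/2-\eps})$. For small $\lambda>0$, let $H(x)=x+\phi(x)$ be the quenched mean position of the particle started at $x$, at an independent exponential time of rate $\lambda$. Then $\phi$ is stationary and $\cL H=-\lambda\phi$. Write $Z\prec\lambda^\gamma$ if $\|Z\|_{L^q(\PP)}\le C_{q,\eta}\lambda^{\gamma-\eta}$ for all $q<\infty$ and $\eta>0$. Below, $c>0$ may change from line to line.

By \eqref{eq:tail}, $\phi(0)\prec\lambda^{-1/2}$. Choose $J$ with $2^J\asymp\lambda^{-1/2}$. Local regularity and a union bound give $\osc_{B_{2^J}}H\prec\lambda^{-1/2}$. For $0\le j\le J$, let $H_j$ be the $\cL$-harmonic function on $B_{2^j}$ with the boundary values of $H$. By \eqref{eq:stamp}, $2^{-j}\sup_{B_{2^j}}|H-H_j|\prec1$. Apply \eqref{eq:in}, with $\alpha$ close to $1$, to $H_J$ and to each $H_j-H_{j+1}$. Summing, we get $\osc_{B_1}H\prec1$. Interior $W^{2,q}$ estimates and stationarity then give
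\begin{equation}\label{eq:gradH}
|\nabla H(0)|+|\nabla^2H(0)|\prec1,
\end{equation}
and likewise for $H'$.

The hypothesis and \eqref{eq:tail} give $\E|\phi-\phi'|\le C\lambda^c$. By interpolation, such a bound also holds in $L^p(\PP)$ for some $p>1$. By \eqref{eq:gradH},
\[
\E|\nabla(\phi-\phi')|^2=-\E\,(\phi-\phi')\cdot\Delta(\phi-\phi')\le C\lambda^c .
\]
Let $e=\omega/\nu-\omega'/\nu'$ and $V=(e\cdot\nabla)H$. Subtracting the equations for $H$ and $H'$, divided by $\nu$ and $\nu'$, we find
\[
V=-\Delta(\phi-\phi')-\nu'^{-1}(\omega'\cdot\nabla)(\phi-\phi')+\lambda(\phi/\nu-\phi'/\nu').
\]
Multiply by $V$, take expectations and integrate the first term by parts. With \eqref{eq:gradH}, this gives $\E|V|^2\le C\lambda^{c}$.

Since $\phi$ is stationary, $\E\det\nabla H=1$. Also $|e|\,|\det\nabla H|\le|V|\,|\nabla H|$. Hence, for any $a>0$,
\[
1\le\E\big[|\nabla H|^2\one_{|e|\le\lambda^a}\big]+\lambda^{-a}\,\E\big[|V|\,|\nabla H|\big].
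\]
If the isotropic Gaussian vector $e(0)$ were nonzero, then for small $a$ the right-hand side would tend to $0$ as $\lambda\to0$, by \eqref{eq:gradH}. So $e=0$, that is, $U_\ell/\nu=U'_{\ell'}/\nu'$. Integrating gives $\nu=\nu'$, and then $U_\ell=U'_{\ell'}$.
\end{proof}

\appendix
\section{Two technical lemmas}\label{app}

The first lemma uses planarity through a loop argument familiar from random walks on planar graphs; compare \cite{YY}.

\begin{lem}\label{l:compact}
Suppose that $\cL_n$ approximates the Laplacian. Let $u_n$ be uniformly bounded $\cL_n$-harmonic functions on an open set. Then a subsequence converges locally uniformly to a harmonic function.
\end{lem}

\begin{proof}
Let $x_n\to x$, and consider the exit distribution from $B_\rho(x_n)$ of the diffusion with generator $-\cL_n$ started at $x_n$. Every limit point integrates each harmonic polynomial to its value at $x$. So these distributions converge to the uniform measure on $\partial B_\rho(x)$.

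Observe the diffusion each time it has moved by a distance $\rho/100$. By the above, any fixed number of steps of this chain converges to a random walk with uniformly distributed directions, locally uniformly in the starting point. The walk follows a given self-crossing polygon with positive probability, and the diffusion stays within $\rho/100$ of the chain. So there is an absolute $c>0$ such that, for fixed $\rho$ and large $n$, locally uniformly in $x$, the following holds. Started on $\partial B_{2\rho}(x)$, with probability at least $c$ the diffusion makes a closed loop around $B_\rho(x)$ before leaving $B_{3\rho}(x)\setminus B_\rho(x)$.

Let $M=\sup_{B_\rho(x)}u_n$ and $m=\inf_{B_{3\rho}(x)}u_n$. For any $\eps>0$, the maximum principle gives a path from $B_\rho(x)$ to $\partial B_{3\rho}(x)$ along which $u_n>M-\eps$. The loop meets this path. By optional stopping, $u_n\ge m+c(M-m)$ on $\partial B_{2\rho}(x)$, and hence inside it. Thus $\osc_{B_\rho(x)}u_n\le(1-c)\osc_{B_{3\rho}(x)}u_n$ for large $n$.

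Iterating, we see that $(u_n)$ is locally equicontinuous. By the first paragraph, every limit point has the mean value property.
\end{proof}

\begin{lem}\label{l:pert}
There are smooth real functions $c_n$ and an absolute constant $C$ such that, for integers $1\le n\le N$, and for $h\in[0,1]$, $i\in\{0,1,2\}$ and $g>0$,
\[
|\partial_h^ic_n(e^{N+h})|\le(CN)^n,\qquad\Big|\Phi(g,e^{N+h})-1-\sum_{n=1}^Nc_n(e^{N+h})g^n\Big|\le(CNg)^{N+1}.
\]
Moreover $\tau c_1'(\tau)\to1/4$ as $\tau\to\infty$.
\end{lem}

\begin{proof}
Here $4\tau\Phi(g,\tau)=\mathbf E|X(\tau)|^2$, for the diffusion with generator $\Delta+\sqrt g\,\omega\cdot\nabla$ and $\omega=\nabla^\perp U^0*\xi$. By It\^o's formula, the time derivative of this quantity is $4+2\sqrt g\,\mathbf E[X(\tau)\cdot\omega(X(\tau))]$. The transposed transition density is that of the drift $-\omega$, which has the law of $\omega$. So, by stationarity, the last expectation equals $\mathbf E[X(\tau)\cdot\omega(0)]=\sqrt g\int_0^\tau\mathbf E[\omega(X(s))\cdot\omega(0)]\dd s$.

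Let $\Delta+\sqrt g\,\cA$ be the generator, on $L^2(\PP)$, of the environment seen from the particle. Let $\phi$ be the first component of $\omega(0)$. We have shown that, for $\operatorname{Re}\lambda>0$,
\begin{equation}\label{eq:laplace}
\lambda^2\int_0^\infty e^{-\lambda\tau}\tau\Phi(g,\tau)\dd\tau=1+g\langle\phi,(\lambda-\Delta-\sqrt g\,\cA)^{-1}\phi\rangle .
\end{equation}
We have $\cA=\cA_+-\cA_+^*$, where $\cA_+$ raises the order of the Wiener chaos by one. The diagonal and off-diagonal estimates of \cite[Section 4.2]{CHT} state that, for $F$ in the $n$-th chaos and $a>0$,
\[
\|(a-\Delta)^{-1/2}\cA_+F\|_{L^2(\PP)}^2\le C(I_1+nI_2)\|(-\Delta)^{1/2}F\|^2_{L^2(\PP)},
\]
where, with $\vartheta$ the angle between $p$ and $q$,
\[
I_1=\sup_p\int\frac{\hat U^0(q)^2\sin^2\vartheta}{a+|p+q|^2}\dd q,\qquad I_2=\sup_{p,p'}|p|\int\frac{\hat U^0(q)^2\sin^2\vartheta}{(a+|p+q|^2)|p'+q|}\dd q .
\]
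Clearly $I_1\le C\log(2+1/a)$, and $\langle\phi,(a-\Delta)^{-1}\phi\rangle$ obeys the same bound. From $\sin^2\vartheta\le\min(1,|p+q|^2/|p|^2)$ and rearrangement we get $I_2\le C$. Therefore, if $a\ge e^{-N-1}$, the operator $(a-\Delta)^{-1/2}\cA(a-\Delta)^{-1/2}$ has norm at most $C\sqrt N$ on the chaoses of order at most $2N$.

Put $R_0=(\lambda-\Delta)^{-1}$ and expand the resolvent $2N$ times. Odd powers of $\cA$ do not contribute, so the right-hand side of \eqref{eq:laplace} equals
\[
1+\sum_{n=1}^Ng^n\hat c_n(\lambda)+g^{N+1}\langle\phi,(\lambda-\Delta-\sqrt g\,\cA)^{-1}(\cA R_0)^{2N}\phi\rangle,\qquad\hat c_n(\lambda)=\langle\phi,R_0(\cA R_0)^{2n-2}\phi\rangle .
\]
Let $\tau=e^{N+h}$. In the sector $|\arg\lambda|\le3\pi/4$ we have $|\lambda+x|\ge c(|\lambda|+x)$ for $x\ge0$. So $\hat c_n$ is analytic there, and $|\hat c_n|\le(CN)^n$ when $|\lambda|\ge1/\tau$. Define $\tau c_n(\tau)$ as the inverse Laplace transform of $\lambda^{-2}\hat c_n$. Deform the contour to the arc $|\lambda|=1/\tau$ and the two rays $\arg\lambda=\pm3\pi/4$. This gives the bounds on $c_n$ and its derivatives.

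We invert the remainder on the line $\operatorname{Re}\lambda=1/\tau$, where the full resolvent has norm at most $\tau\le e^{N+1}$. For $F$ of order at most $2N$ we have $\|\cA F\|_{L^2(\PP)}\le C\sqrt N\|(-\Delta)^{1/2}F\|_{L^2(\PP)}$. Hence $\|(\cA R_0)^{2N}\phi\|_{L^2(\PP)}\le(CN)^{N+1/2}$. As $\int|\lambda|^{-2}|\dd\lambda|\le C\tau$, the remainder bound follows after increasing $C$.

Finally, $\langle\phi,e^{s\Delta}\phi\rangle=1/(4(1+s))$. So $c_1(\tau)=\int_0^\tau\frac{1-s/\tau}{4(1+s)}\dd s$, and $\tau c_1'(\tau)\to1/4$.
\end{proof}

\end{document}
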